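# Torsion Points on Kummer Covers of Large Degree and Torsion Packets in the Superelliptic Case

Claude

*Autonomous unpublished manuscript*

## Preface

Kiepert's determinant [K] is an equation for the division points of an elliptic curve. Ônishi [Ô] extended it to the curves $y^3=x^4+\cdots$ and proposed to treat all the curves $y^n=f(x)$. In higher genus the division points lying on the curve are detected by the rank of a part of Kiepert's matrix, and by Raynaud [R] they are finite in number. The formula does not tell which points they are, and that is the problem studied here.

The answer is known for the Fermat curves and several of their quotients ([C], [CTT], [GS]), for $y^n=x^s+1$ ([Ar]), and for a generic $f$ ([PS], [Ar]). For an arbitrary curve, [Kü] bounds the number of torsion points in terms of the genus. It neither locates them nor bounds their orders.

We solve the problem for *every* $f$ when $n$ is large compared with $s=\deg f$. Let $f\in\mathbf C[x]$ have simple roots, and let $n\ge\exp(10^9s^6)$ be prime to $s$. We prove that the torsion points of $y^n=f(x)$ are the branch points, together with the points over $x=b$ if $f=a(x-b)^s+c$. Every other torsion packet is a single point. This follows from a lower bound $(\log n)/2s^2$ for Néron–Tate heights (Theorem 4.3).

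The height inequality itself holds on the cover $y^n=f$ of an arbitrary curve, with constants depending only on the degree of $f$. In particular they do not depend on the genus (Theorem 3.7), and trigonal curves that are not purely trigonal are included. By a different argument we show that, as soon as $n>2s$, only finitely many curves $y^n=f(x)$ carry a torsion point other than a branch point (Theorem 5.3).

The term $\log n$ comes from the primes dividing $n$, as in the height bound of [AD]. The difficulty is to bound the archimedean terms when the curve is allowed to degenerate. We compare them with the corresponding terms on covers of degree at most $s$, where positivity of the height controls them. The comparison uses the magnetic Hardy inequality of Laptev and Weidl [LW]. The use of Green functions of subdomains together with the Hodge index theorem follows Bost and Charles [BC].

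Some condition on $n$ is necessary: on the curves of [Ô] the orders of torsion points are unbounded (Remark 5.5). Our threshold is surely far from the best one, and we do not list the finitely many exceptions between $2s$ and that threshold.

**Conventions.** Curves are smooth, projective and connected. A *torsion packet* is a class of points under the relation "$P-Q$ has finite order in the Jacobian". For a place $v$ of a number field $K$, the absolute value $|\ |_v$ extends a usual one of $\mathbf Q$, and $w_v=[K_v:\mathbf Q_v]/[K:\mathbf Q]$. We write $h$ for the logarithmic Weil height, and $\hat h$ for the Néron–Tate height attached to twice the theta divisor. For a symmetric bilinear form $E$ we write $E(D)=E(D,D)$. We fix $s\ge2$ and put
$$n_0(s)=\exp(10^9s^6).$$

**Contents**

1. Preliminaries
2. Local pairings (General case)
3. The height inequality (General case)
4. Torsion packets (Superelliptic case)
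5. The range $n>2s$

## 1. Preliminaries

Let $X$ be a curve and let $f$ be a function of degree $s$ on $X$ that is not a proper power. For every $n\ge1$ the equation
$$y^n=f \tag{1.1}$$
defines a curve $X_n$, on which $\mu_n$ acts through $y$. The function $y$ has degree $s$. Let $m(P)$ be its multiplicity at $P$, and let $F_P$ be its fibre through $P$, counted with multiplicities.

> **Definition 1.2.** A point $P\in X_n$ is *special* if $y(P)\in\{0,\infty\}$ or $m(P)=s$. A *fibre divisor* is a divisor $D=\sum d_iP_i$ of degree zero, with real coefficients, supported on one fibre $y=r$ with $r\ne0,\infty$. We put $\|D\|^2=\sum d_i^2/m(P_i)$.

For a non-special point $P$, the fibre divisor $D_P=P-F_P/s$ satisfies
$$\frac1{s^2}<\|D_P\|^2=\frac1{m(P)}-\frac1s<1. \tag{1.3}$$
Let $M=\operatorname{lcm}(1,\dots,s)$, let $\Gamma\subset\mu_n$ be the subgroup of $M$-th powers, and put
$$e=1-\frac1{|\Gamma|}\sum_{\sigma\in\Gamma}\sigma. \tag{1.4}$$
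We have $|\Gamma|\ge n/s!$. If $\mu_n$ acts on a set of at most $s$ elements, then $\Gamma$ acts trivially on it.

> **Lemma 1.5.** *If $P$ is not special and $Q$ is special, then $e(P-Q)=eD_P$ in $\operatorname{Jac}(X_n)\otimes\mathbf Q$.*

*Proof.* The divisors $F_P$ and $F_Q$ are linearly equivalent. The divisor $Q-F_Q/s$ is either zero or supported over $y=0$ or $y=\infty$. The points there are fixed by $\Gamma$, so they are killed by $e$. ∎

Until Theorem 3.7, all curves and points are defined over a sufficiently large number field $K$. At a point $p\in X$ with $f(p)\ne0,\infty$ we choose a local parameter $\tau$ such that
$$f/f(p)-1=\tau^{m}(1+O(\tau)),$$
and we use the same parameter at all points above $p$.

We recall some potential theory. For a curve $Y$ over $K$, let $Y_v$ be its Riemann surface or Berkovich curve at $v$. A divisor $D=\sum d_iP_i$ of degree zero has a *potential* $U_D$ on $Y_v$, unique up to a constant. It is harmonic off the support of $D$, and $U_D+d_i\log|\tau_i|_v$ is bounded near $P_i$. The value of such a function at $P_i$ always means the limit of this last expression. For $D'=\sum d_j'P_j'$ of degree zero put $E_v(D,D')=\sum d_j'U_D(P_j')$. This form is symmetric and vanishes for almost all $v$. The theorem of Néron, Faltings and Hriljac reads
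$$\hat h(D)=-\sum_vw_vE_v(D)\ \ge 0. \tag{1.6}$$
See [F], [H], and [Gr] for divisors with common support; for the finite places see [Z] and [T]. Automorphisms preserve $\hat h$, so $\hat h(D)\ge\hat h(eD)$ on $X_n$.

Let $\Omega\subset Y_v$ be the full inverse image, under a non-constant rational function, of an open set identified with a disc $B=\{|z|_v<R\}$. Let $g_\Omega\ge0$ be its Green function with zero boundary values. It is symmetric and increases with $\Omega$. We define $E_\Omega$ by using $g_\Omega$ in place of the global potentials. Then
$$\sum_{z(x')=t}m(x')\,g_\Omega(x,x')=g_B(z(x),t), \tag{1.7}$$
since both sides have the same poles and boundary values. For $D$ of degree zero supported in $\Omega$ we also have
$$E_v(D)\ge E_\Omega(D), \tag{1.8}$$
since the difference is the energy of the measure obtained by sweeping $D$ onto $\partial\Omega$.

> **Lemma 1.9.** *Suppose that $z:\Omega\to B$ has degree $s$, and that $z=c\,\tau_i^{m_i}(1+\cdots)$ at each of its zeros $P_i$. Put $L=\log(R/|c|_v)$, and let $D=\sum d_iP_i$.*
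>
> (1) *We have $E_\Omega(D)=L\|D\|^2-\gamma_\Omega(D)$, where*
> $$\gamma_\Omega(D)=\sum_{i<j}m_im_j\,g_\Omega(P_i,P_j)\Big(\frac{d_i}{m_i}-\frac{d_j}{m_j}\Big)^2\ge0 .$$
> (2) *We have $E_\Omega(D_{P_i})=g_\Omega(P_i,P_i)-L/s$.*
>
> (3) *If $D'$ is supported over $z=t\neq0$, then $|E_\Omega(D,D')|\le\|D\|\,\|D'\|\,g_B(0,t)$.*

*Proof.* Letting $x\to P_i$ in (1.7), we get $\sum_jm_jg_\Omega(P_i,P_j)=L$. This gives (1) and (2). For (3), write
$$E_\Omega(D,D')=\sum_{i,j}\frac{d_i}{m_i}\,\frac{d_j'}{m_j'}\cdot m_im_j'\,g_\Omega(P_i,P_j'),$$
and apply the Cauchy–Schwarz inequality and (1.7). ∎

## 2. Local pairings (General case)

In this section and the next we assume $n\ge n_0(s)$. Let $D$ and $D'$ be fibre divisors on $X_n$, lying over $y=r$ and $y=r'$. Put $\lambda_v(t)=\log^+(1/|t-1|_v)$, so that
$$\sum_vw_v\lambda_v(t)=h(t-1)\le h(t)+\log2\qquad(t\ne1). \tag{2.1}$$
We define a symmetric $\mu_n$-invariant pairing $I_v$ of fibre divisors at each place, and extend it bilinearly.

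> **Lemma-Definition 2.2.** *Let $v$ be finite, and let $\Omega_r=\{|y/r-1|_v<1\}\subset (X_n)_v$. Put $I_v(D,D')=E_{\Omega_r}(D,D')$ if $\Omega_r=\Omega_{r'}$, and $I_v(D,D')=0$ otherwise. Then:*
>
> (1) $I_v(D)=\|D\|^2\log|n|_v-\gamma_{\Omega_r}(D)$;
>
> (2) $|I_v(D,D')|\le\|D\|\,\|D'\|\,\lambda_v(r'/r)$ *if $r\ne r'$;*
>
> (3) $E_v(eD,eD')=I_v(eD,D')$.

*Proof.* Since $y/r-1=n^{-1}\tau_i^{m_i}(1+\cdots)$, assertions (1) and (2) follow from 1.9.

Any two of the sets $\Omega_r$ are equal or disjoint. The boundary of $\Omega_{r'}$ lies over the point of the Berkovich line given by the disc $|y|_v\le|r'|_v$. This point is fixed by $\mu_n$ and has at most $s$ preimages, so $\Gamma$ fixes each of them. Hence the potential $eU_D$ of $eD$ vanishes on $\partial\Omega_{r'}$. On $\Omega_{r'}$ it is therefore the Green potential of the part of $eD$ lying there. Thus $E_v(eD,D')=I_v(eD,D')$, and (3) follows because $e$ is a self-adjoint idempotent. ∎

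Now let $v$ be infinite. Put $z=n\log(y/r)$, with the branch vanishing at $y=r$, and let $\Omega_r=\{|z|<1\}\subset(X_n)_v$. This set maps isomorphically onto its image in $X_v$, and that image lifts isomorphically to every $X_q$. Let $dA$ be the area form of the metric $|df/f|$, which equals $|dz|$ on $\Omega_r$.

If $\phi$ is real and harmonic on $\Omega_r$, then the trace of $\phi^2$ under $z$ is subharmonic on the unit disc. Hence
$$\Big(\sum d_i\phi(P_i)\Big)^2\le\|D\|^2\sum m_i\phi(P_i)^2\le\|D\|^2\,\frac1\pi\int_{\Omega_r}\phi^2dA .$$
By the Riesz representation theorem there is a unique real harmonic $\rho\in L^2(\Omega_r)$ such that the measure $\nu=\rho\,dA/\pi$ satisfies $\int\phi\,d\nu=\sum d_i\phi(P_i)$ for all harmonic $\phi\in L^2(\Omega_r)$. It has total mass zero, and
$$\frac1\pi\int\rho^2dA\le\|D\|^2. \tag{2.3}$$
Let $\nu'$ be attached to $D'$ in the same way. We use $E_v$ and $E_\Omega$ also for the energies of such measures. On them both forms are positive semidefinite.

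> **Lemma-Definition 2.4.** *For infinite $v$ put $I_v(D,D')=E_v(D,D')-E_v(\nu,\nu')$. Then:*
>
> (1) $I_v(D)\le E_{\Omega_r}(D)\le0$, *and $I_v(D)$ does not change if $D$ and $\nu$ are transferred to another $X_q$;*
>
> (2) $|I_v(D,D')|\le\sqrt s\,\|D\|\,\|D'\|\,\big(\lambda_v(r'/r)+5\big)$ *if $r\ne r'$;*
>
> (3) $E_v(eD,eD')=I_v(eD,D')+E_v(e\nu,e\nu')$.

*Proof.* Let $u$ be a potential of $D-\nu$. For $x,x'$ outside the closure of $\Omega_r$, the function $U_{x-x'}$ is bounded and harmonic on $\Omega_r$. So its integral against $D-\nu$ is zero, and $u(x)=u(x')$ by symmetry. We may therefore take for $u$ the Green potential of $D-\nu$ on $\Omega_r$, extended by zero. Define $u'$ in the same way. Then
$$I_v(D,D')=\sum_j d_j'\,u(P_j')+\int u'\,d\nu. \tag{2.5}$$
For $D'=D$ this equals $E_{\Omega_r}(D)-E_{\Omega_r}(\nu)$. So (1) follows from 1.9(1) with $L=0$.

By (1.7), the Green potential of $D$ is at most $\|D\|\log(1/|z|)$ in absolute value. Again by (1.7),
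$$\frac1\pi\int g_{\Omega_r}(x,\cdot)^2dA\le\frac1\pi\int_{|t|<1}\Big(\log\frac2{|z(x)-t|}\Big)^2dA(t)\le4 .$$
With (2.3) this gives $|u|\le\|D\|\,(\log(1/|z|)+2)$ on $\Omega_r$. If $D'$ lies in $\Omega_r$, at $z=z'$, then $|r'/r-1|\le|z'|$. Also $\sum|d_j'|\le\sqrt s\,\|D'\|$. So the first term of (2.5) is at most $\sqrt s\,\|D\|\|D'\|(\lambda_v(r'/r)+2)$ in absolute value. The same pointwise bound gives $\frac1\pi\int u'^2dA\le9s\|D'\|^2$, so the second term is at most $3\sqrt s\,\|D\|\|D'\|$. This proves (2). Assertion (3) follows from the definition. ∎

> **Proposition 2.6.** *The sum $H=-\sum_vw_vI_v$ has only finitely many non-zero terms on any pair of fibre divisors, and:*
>
> (1) $H(D)\ge\|D\|^2\log n$;
>
> (2) $|H(D,D')|\le\sqrt s\,\|D\|\,\|D'\|\,\big(h(r'/r)+6\big)$ *if $r\ne r'$;*
>
> (3) *for $Z=D-D'$,*
> $$\hat h(eZ)=H(Z)-\frac1{|\Gamma|}\sum_{\sigma\in\Gamma}H(\sigma Z,Z)-\sum_{v\mid\infty}w_vE_v\big(e(\nu-\nu')\big).$$

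*Proof.* For different fibres, finiteness follows from 2.2(2). Then 2.2(3) gives $E_v(eD)=(1-|\Gamma|^{-1})I_v(D)$ for almost all $v$, so $I_v(D)=0$ for almost all $v$. The three assertions are obtained by summing 2.2 and 2.4, using (1.6), (2.1) and $\sum_{v\nmid\infty}w_v\log|n|_v=-\log n$. ∎

## 3. The height inequality (General case)

It remains to bound the last term of 2.6(3). At a single place it need not be small, because $X_v$ may be nearly degenerate. We bound its average over the places. Let $E_v^{(q)}$ and $\hat h^{(q)}$ denote the energy and the height on $X_q$. A fibre divisor is transferred to $X_q$ by projecting it to $X$ and lifting it to one fibre of $f^{1/q}$.

> **Lemma 3.1.** *If $q^2\le n$, then*
> $$\hat h^{(q)}(D)+\sum_{v\mid\infty}w_vE^{(q)}_v(\nu)\le3H(D).$$

*Proof.* Let $v$ be finite, and let $\Omega'=\{|f/r^n-1|_v<|nq|_v^2\}\subset X_v$. The binomial series for the $n$-th and $q$-th roots of $f/r^n$ converge on $\Omega'$. So $\Omega'$ lifts isomorphically to $X_q$, and also to a subset of $\Omega_r\subset (X_n)_v$. In particular $\gamma_{\Omega'}(D)\le\gamma_{\Omega_r}(D)$. By (1.8), 1.9(1) and 2.2(1),
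$$E_v^{(q)}(D)\ge\|D\|^2\log|nq|_v^2-\gamma_{\Omega'}(D)\ge I_v(D)+\|D\|^2\log|nq^2|_v .$$
For infinite $v$ we have $E^{(q)}_v(D)=I_v(D)+E_v^{(q)}(\nu)$ by 2.4(1). Summing and using (1.6), we find that the left side of the lemma is at most $H(D)+\|D\|^2\log(nq^2)$. Now apply 2.6(1). ∎

Fix an infinite place and put $\theta=\arg f$. For $\kappa\in\mathbf R$, and for a smooth complex function $u$ with compact support on $X_v\setminus f^{-1}\{0,\infty\}$, define
$$Q_\kappa(u)=\frac1{2\pi}\int|du+i\kappa u\,d\theta|^2dA,\qquad
\mathcal E_v(\kappa)=\sup_{u\neq0}\frac{\big|\int e^{i\kappa\operatorname{Im}z}u\,d\nu\big|^2}{Q_\kappa(u)} .$$
The number $\mathcal E_v(\kappa)$ depends only on $\kappa$ modulo $\mathbf Z$.

The energy of $\nu$ on $X_q$ is the supremum of $|\int U d\nu|^2$ over the functions with $\frac1{2\pi}\int|dU|^2dA=1$. Removing finitely many points does not change this supremum. Write $U=\sum_{j=0}^{q-1}(f^{1/q}/|f^{1/q}|)^ju_j$, with $u_j$ defined on $X_v$. Its Dirichlet integral is $q\sum_j Q_{j/q}(u_j)$. Hence, for every $q$,
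$$E_v^{(q)}(\nu)=\frac1q\sum_{j=0}^{q-1}\mathcal E_v(j/q). \tag{3.2}$$

> **Lemma 3.3.** *Let $\kappa_0$ be a fraction with denominator at most $s$ that is nearest to $\kappa$, and put $\varepsilon=|\kappa-\kappa_0|$. Then*
> $$\varepsilon^2\,\mathcal E_v(\kappa)\le2\|D\|^2,\qquad \mathcal E_v(\kappa)\le8\,\mathcal E_v(\kappa_0)+4\|D\|^2 .$$

*Proof.* Put $N(u)^2=\frac1{2\pi}\int|u|^2dA$. Almost every level set of $|f|$ is a union of circles, each of length $2\pi q$ for some $q\le s$. On such a circle the operator $-i\,d/d\theta+\kappa$ has the eigenvalues $\kappa+a/q$ with $a\in\mathbf Z$, and all of them have absolute value at least $\varepsilon$. Integrating over the level sets, we obtain the Hardy inequality
$$\varepsilon N(u)\le Q_\kappa(u)^{1/2}. \tag{3.4}$$
By (2.3) we have $\int|u|\,d|\nu|\le\sqrt2\,\|D\|N(u)$. This gives the first assertion.

Since $|d\theta|=1$, (3.4) also gives $Q_{\kappa_0}(u)^{1/2}\le2Q_\kappa(u)^{1/2}$. Since $|\operatorname{Im}z|\le1$ on the support of $\nu$,
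$$\Big|\int e^{i\kappa\operatorname{Im}z}u\,d\nu\Big|
\le\Big|\int e^{i\kappa_0\operatorname{Im}z}u\,d\nu\Big|+\sqrt2\,\varepsilon\|D\|N(u)
\le\Big(2\mathcal E_v(\kappa_0)^{1/2}+\sqrt2\,\|D\|\Big)Q_\kappa(u)^{1/2}.$$
Squaring gives the second assertion. ∎

> **Lemma 3.5.** *On $X_n$ we have $\sum_{v\mid\infty}w_vE_v(\nu)\le H(D)/20$.*

*Proof.* Modulo $\mathbf Z$ there are at most $s^2$ fractions $\kappa_0$ with denominator at most $s$. For each of them, 3.1, (3.2) and $\hat h^{(q)}\ge0$ give
$$\sum_{v\mid\infty} w_v\mathcal E_v(\kappa_0)\le3sH(D).$$
Put $\delta=1/(2000s^3)$. At most $3\delta n$ of the numbers $j/n$ lie within $\delta$ of a given $\kappa_0$ modulo $\mathbf Z$. In (3.2) with $q=n$, we apply the second bound of 3.3 to these numbers and the first bound to all the others. This gives
$$\sum_{v\mid\infty}w_vE_v(\nu)\le\frac2{\delta^2}\|D\|^2+72s^3\delta\,H(D).$$
By 2.6(1) and $\log n\ge10^9s^6$, the two terms are at most $0.008\,H(D)$ and $0.036\,H(D)$. ∎

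> **Theorem 3.6** (Height inequality). *Let $n\ge n_0(s)$. Every fibre divisor $D$ satisfies $\hat h(eD)\ge\frac34H(D)$. If $D$ and $D'$ lie over $r\ne r'$, then*
> $$\hat h(D-D')\ge\tfrac34\big(H(D)+H(D')\big)-3\sqrt s\,\big(\|D\|^2+\|D'\|^2\big)\,h(r'/r).$$

*Proof.* Put $S=H(D)+H(D')$ and $\beta=\sqrt s\,(\|D\|^2+\|D'\|^2)(h(r'/r)+6)$. We estimate the three terms of 2.6(3).

By 2.6(2) we have $H(Z)\ge S-\beta$.

Expand $H(\sigma Z,Z)$ into four terms. In each of them the two divisors lie in the same fibre for at most one $\sigma$. On a single fibre $H$ is positive semidefinite, so these cases contribute at most $2S/|\Gamma|$ to the average. The other cases contribute at most $2\beta$, by 2.6(2) and because roots of unity do not change heights.

The last term is at most $2\sum_{v\mid\infty} w_v(E_v(\nu)+E_v(\nu'))\le S/10$, by 3.5.

Thus $\hat h(eZ)\ge(0.9-2/|\Gamma|)S-3\beta$. By 2.6(1), the part of $3\beta$ coming from the constant $6$ is at most $18\sqrt s\,S/\log n$. This proves the second assertion. The first follows from the same computation with $D'=0$, in which only heights of roots of unity occur. ∎

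> **Theorem 3.7.** *Let $X$ be a complex curve of any genus, and let $f$ be a function of degree $s$ on $X$ that is not a proper power. Let $n\ge n_0(s)$, let $P\in X_n$ be non-special, and let $Q\neq P$.*
>
> (1) *If $Q$ is special or $f(Q)=f(P)$, then $P-Q$ has infinite order. If moreover the data are defined over $\overline{\mathbf Q}$, then*
> $$\hat h(P-Q)\ge\frac{\log n}{2s^2}. \tag{3.8}$$
> (2) *If $X$ and $f$ are defined over $\overline{\mathbf Q}$ and $n$ is large enough in terms of $(X,f)$, then (3.8) holds for all such algebraic points $P$ and $Q$, with no further condition on $Q$.*

*Proof.* (1) Assume first that the data are algebraic.

- If $Q$ is special, use 1.5 and apply 3.6 to $D_P$.
- If $y(Q)=y(P)$, apply 3.6 to $D=P-Q$, for which $\|D\|^2\ge2/s$.
- Otherwise $P-Q=D_P-D_Q$ in $\operatorname{Jac}(X_n)\otimes\mathbf Q$. Here $y(Q)/y(P)$ is a root of unity, so the error term in 3.6 vanishes.

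In each case (3.8) follows from 2.6(1) and (1.3).

Suppose that $P-Q$ were torsion for some complex data. Spread out the data, and a function whose divisor is a multiple of $P-Q$, over a variety defined over $\overline{\mathbf Q}$. On a dense open set of that variety the degree of $f$, the multiplicities, the hypotheses on $P$ and $Q$, and the irreducibility of $X_q$ for $q\le s$ and $q=n$ all persist. An algebraic point of this open set contradicts (3.8).

(2) By (1) we may assume that $Q$ is non-special and $f(Q)\ne f(P)$. Since $f$ is not a proper power, the Riemann–Hurwitz formula provides a fixed $q$ such that $X_q$ has positive genus. On $X_q$ all the fibres $F_P$ have the same class. So the usual comparison of heights on this fixed curve, together with 3.1, gives
$$h(f(P))\le c\,\big(\hat h^{(q)}(D_P)+1\big)\le4c\,H(D_P),$$
where $c$ depends only on $(X,f)$. The same holds for $Q$. Hence
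$$h\big(y(Q)/y(P)\big)\le\frac{4c}n\big(H(D_P)+H(D_Q)\big).$$
For large $n$, Theorem 3.6 gives $\hat h(P-Q)\ge\frac12(H(D_P)+H(D_Q))$. ∎

> **Corollary 3.9.** *Let $n\ge n_0(3)$. Let $C$ be a curve of positive genus defined by an irreducible equation*
> $$w^3+a(y^n)w^2+b(y^n)w+c(y^n)=0,$$
> *where $a,b,c$ are complex polynomials of any degrees. Embed $C$ in its Jacobian by means of a pole of $y$. Then every torsion point of $C$ is a zero, a pole or a total ramification point of $y$.*

*Proof.* Take $X=C/\mu_n$ and $f=y^n$. If $f$ were a proper power, it would be a cube. Irreducibility would then force $3\nmid n$, so $y$ would be the cube of a function of degree one on $C$. This is impossible in positive genus. Now apply 3.7(1). ∎

## 4. Torsion packets (Superelliptic case)

From now on $X=\mathbf P^1$, the function $f$ is a polynomial with $s$ simple roots $a_1,\dots,a_s$, and $n$ is prime to $s$. We write $C$ for the curve
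$$y^n=f(x), \tag{4.1}$$
and $\infty$ for its unique point at infinity. The special points are the $s+1$ branch points $(a_i,0)$ and $\infty$, together with the $n$ points over $x=b$ when $f=a(x-b)^s+c$. In this case 3.7(2) can be made uniform in $f$.

> **Lemma 4.2.** *Let $n\ge n_0(s)$, let $f$ and the non-special point $P$ be algebraic, and let $x_*$ be a root of $f'$. Then*
> $$h\big(f(x_*)/f(P)\big)\le4s^4H(D_P).$$

*Proof.* Put $b_i=1/(a_i-x(P))$, so that
$$f/f(P)=\prod_i\big(1-b_i(x-x(P))\big).$$
Put $\varrho_v=1/\max_i|b_i|_v$. Then $h_P=-\sum w_v\log\varrho_v$ is the height of the point $(b_1:\dots:b_s)$. We bound $g_{\Omega_r}(P,P)$, where $r=y(P)$, using $x-x(P)$ as the local parameter. By the product formula this change of parameter does not affect the sum over $v$.

Let $v$ be finite. We have $|f/f(P)-1|_v<1$ on $\Omega_r$. At the boundary point of the open disc of radius $\varrho_v$ about $x(P)$, this absolute value equals $1$. So $x$ maps the component of $\Omega_r$ containing $P$ into that disc, and $g_{\Omega_r}(P,P)\le\log\varrho_v$.

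Let $v$ be infinite. The component is then a plane domain that omits the $a_i$. It is simply connected, being a component of the inverse image of a Jordan domain under a polynomial. Koebe's theorem gives $g_{\Omega_r}(P,P)\le\log4\varrho_v$.

By 1.9(2) and 2.4(1) we conclude that
$$H(D_P)\ge h_P-\log4-\frac{\log n}s .$$
Since also $H(D_P)\ge s^{-2}\log n$, it follows that $h_P+2\le2s^2H(D_P)$.

We may assume $x_*\ne x(P)$. Then $t=1/(x_*-x(P))$ is a root of the non-zero polynomial $\sum_ib_i\prod_{j\ne i}(t-b_j)$, and $f(x_*)/f(P)=\prod(1-b_i/t)$. Dividing $t$ and all the $b_i$ by $b_1$, we get $h(t/b_1)\le s\,h_P+\log(s2^s)$. Hence $h(1-b_i/t)\le2s(h_P+2)$ for each $i$, and the lemma follows. ∎

> **Theorem 4.3** (All torsion packets). *Let $f\in\mathbf C[x]$ have degree $s\ge2$ and simple roots. Let $n\ge\exp(10^9s^6)$ be prime to $s$, and let $P\ne Q$ be points of $y^n=f(x)$. Then $P-Q$ has finite order if and only if both points are special. If the data are algebraic and the two points are not both special, then*
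> $$\hat h(P-Q)\ge\frac{\log n}{2s^2}.$$
> *In particular, the torsion points for the base point $\infty$ are the branch points, together with the points over $x=b$ if $f=a(x-b)^s+c$.*

*Proof.* The divisor of $x-a_i$ is $n\,(a_i,0)-n\infty$. If $P\neq\infty$ and $m(P)=s$, the divisor of $y-y(P)$ is $sP-s\infty$. So the special points lie in one packet.

For the converse it suffices to prove the height bound, by the specialization argument of 3.7. By 3.7(1) we may assume that both points are non-special and that $f(P)\ne f(Q)$. Put $S=H(D_P)+H(D_Q)$. We have $f(x_*)\neq0$, because the roots of $f$ are simple. Applying 4.2 to $P$ and to $Q$ with the same $x_*$, we get
$$h\big(y(Q)/y(P)\big)=\frac1n\,h\big(f(Q)/f(P)\big)\le\frac{4s^4}n\,S.$$
By 3.6 and (1.3),
$$\hat h(P-Q)\ge\Big(\frac34-\frac{24s^{9/2}}n\Big)S\ge\frac S2 .$$
The bound now follows from 2.6(1). ∎

Let $\varphi_1=1,\varphi_2,\dots$ be the monomials $x^iy^j$ with $j<n$, arranged by their pole order at $\infty$. Kiepert-type formulae such as [Ô, Corollary 5.2] evaluate the Wronskian of $\varphi_1,\dots,\varphi_N$. Let $K_N$ be the part of the Wronskian matrix formed by the entries $d^k\varphi_j/dx^k$, where $0\le k<N$ and $\varphi_j$ has pole order at most $N$.

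> **Corollary 4.4** (Kiepert-type matrices). *Under the hypotheses of 4.3, the columns of $K_N(P)$ are linearly independent for every $N\ge1$ and every non-special $P$.*

*Proof.* A relation among the columns gives a non-zero function with a zero of order at least $N$ at $P$ and a single pole, of order at most $N$, at $\infty$. Its divisor is then $NP-N\infty$, which contradicts 4.3. ∎

## 5. The range $n>2s$

In this section we use the relative Manin–Mumford theorem of Gao and Habegger [GH, Theorem 1.1], in the following form.

*Let an abelian scheme of relative dimension $g$ be given over a smooth irreducible complex variety $Y$. Suppose that the multiples of a section are Zariski dense in the scheme, and that the section is torsion at a Zariski dense set of points of $Y$. Then $\dim Y\ge g$.*

We also need two facts about Lauricella integrals. They belong to the theory of Deligne and Mostow ([DM], [L]), and we include the proof. Let $b_0,\dots,b_l\in\mathbf C$ be distinct, with $l\ge1$, and let $0<\mu_j<1$. By a *period* of
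$$\eta=\prod_j(t-b_j)^{-\mu_j}dt \tag{5.1}$$
we mean a linear combination of integrals of branches of $\eta$ along paths joining the $b_j$. If $\sum\mu_j=1$, we normalize $\eta$ by its residue at $t=\infty$. The periods are then invariant under affine substitutions, and they include the constants.

> **Lemma 5.2.** (1) *If $\sum\mu_j=1$, the periods define locally an immersion of the space of configurations $(b_j)$ modulo affine substitutions.*
>
> (2) *If $\sum\mu_j<1$, the periods are not all zero.*

*Proof.* Put $\Phi(t)=\int_{b_0}^t\eta$. Near $b_j$, each branch of $\Phi$ is a period plus $(t-b_j)^{1-\mu_j}$ times a unit.

(1) Let $\delta$ be an infinitesimal variation of the $b_j$ that leaves all periods stationary. Every branch of $\delta\Phi/\Phi'$ is then holomorphic at $b_j$, with the value $-\delta b_j$. So this function is entire. It is $O(t)$ at infinity, hence affine. Thus $\delta$ comes from an affine substitution.

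(2) If all periods vanished, $\Phi/\Phi'$ would in the same way be an affine function. It would vanish at $b_0$ and $b_1$, hence identically, which is absurd. ∎

> **Theorem 5.3.** *Let $n>2s$ be prime to $s$. Up to affine substitutions in $x$ and rescaling of $y$, there are only finitely many pairs $(C,P)$ such that $C$ is a complex curve (4.1), the point $P$ is not a branch point, and $P-\infty$ has finite order. In particular the orders of the torsion points on all these curves are bounded.*

*Proof.* After the substitution $t=1/(x-x(P))$, the pair takes the form
$$y^n=(t-b_0)^{-s}\prod_{j=1}^s(t-b_j),\qquad P=(t=\infty,\ y=1),$$
where the base point $O$ now lies over $b_0$. So the pairs are parametrized by the space $T$ of configurations $(b_0,\dots,b_s)$ modulo affine substitutions. This is the complement of the hyperplanes $b_i=b_j$ in $\mathbf P^{s-1}$. Suppose that the theorem fails. Then the points at which $P-O$ is torsion are Zariski dense in some smooth irreducible locally closed $Y\subset T$ of dimension $d\ge1$.

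(1) *Periods and Betti coordinates.* For $k=1,2$, the form $\eta_k=y^{-k}dt/(t-b_0)$ is of type (5.1), with
$$\mu_0=1-\frac{sk}n,\qquad \mu_j=\frac kn\quad(j\ge1).$$
These numbers lie in $(0,1)$ because $n>2s$, and their sum is $1$. A form with the same character as $\eta_k$ that is regular over all finite $t$ is a polynomial multiple of $\eta_k$. Hence no non-zero holomorphic form has this character.

Let $\xi$ be the differential with simple poles of residues $1$ and $-1$ at $P$ and $O$, and with purely imaginary periods. Its component with the character of $\eta_k$ has no pole at $O$, since $O$ is fixed by $\mu_n$. Comparing residues, we see that this component is $-\eta_k/n$.

Let $\mathbf b$ be the vector of periods of $\xi/2\pi i$ on the curve punctured at $O$ and at the orbit of $P$. It is a real-analytic function, locally on $T$. Apart from constant entries, it gives the coordinates of $P-O$ with respect to a basis of the period lattice. So a spanning tuple $p_k$ of periods of $\eta_k$ has the form $p_k=L_k\circ\mathbf b$, with $L_k$ a constant real-linear map.

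(2) *The two spaces of periods coincide on $Y$.* After shrinking $Y$, a multiple of the section $P-O$ generates an abelian subscheme, of relative dimension $g$ say. By [GH] we have $g\le d$. Locally on $Y$, the function $\mathbf b$ takes its values in a real affine space $W$ of dimension $2g$.

By 5.2(1), each $p_k$ has real rank $2d$. Hence $g=d$, the map $\mathbf b$ is a local diffeomorphism from $Y$ to $W$, and $L_k$ is injective on $W$. The image of $p_k$ is a complex manifold that is open in $L_k(W)$, so $L_k(W)$ is a complex affine space of dimension $d$. The real affine map $L_2L_1^{-1}$ is holomorphic on an open set, so it is complex affine.

Therefore the periods of $\eta_1$ and those of $\eta_2$ span the same space $\mathcal L$ of functions on $Y$, and $\dim\mathcal L=d+1$. This persists under analytic continuation along $Y$.

(3) *Behaviour at the boundary.* The closure of $Y$ in $\mathbf P^{s-1}$ meets the hyperplane $b_0=b_1$. Let $Z$ be a prime divisor over that hyperplane in the normalization of the closure. Let $o$ be a general point of $Z$, and let $u$ be a local equation of $Z$ at $o$. We work near $o$, with $\arg u$ in a bounded interval.

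On $Z$ the points $b_j$ merge into at least two clusters, and some cluster $I$ has at least two members. The total weight $\mu_I$ of any cluster is less than $1$. So the part of a period integral lying within distance $\epsilon$ of a cluster is $O(\epsilon^{1-\mu_I})$. It follows that every period of the merged configuration on $Z$ is a limit of periods on $Y$. Apply 5.2(1) to the merged configuration, which varies with $d-1$ parameters. It shows that $\mathcal L$ contains $d$ functions, the constant included, whose limits on $Z$ are linearly independent.

For $i\in I$ write $b_i=b+u^ab_i'$, where $a\ge1$, the functions $b$ and $b_i'$ are holomorphic, and the values $b_i'(o)$ are not all equal. Substitute $t=b+u^at'$ and apply 5.2(2) to the distinct values among the $b_i'(o)$. For $k=1,2$ we obtain a period $\Pi_k\in\mathcal L$ of $\eta_k$, taken inside the cluster, which tends to zero along $Z$ and satisfies
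$$\Pi_k=u^{a(1-\mu_I)}\big(c_k+o(1)\big),\qquad c_k\ne0,$$
at $o$. The number $1-\mu_I$ equals $1-|I|k/n$ if $0\notin I$, and $(s+1-|I|)k/n$ if $0\in I$. In both cases it takes different values for $k=1$ and $k=2$. So $\Pi_1$ and $\Pi_2$ are linearly independent.

Together with the $d$ functions found above, they give $\dim\mathcal L\ge d+2$. This contradicts (2). ∎

> **Corollary 5.4.** *Fix $s\ge2$, and let $n$ run over all integers greater than $2s$ and prime to $s$. Up to isomorphism, and apart from the curves $y^n=x^s+1$, only finitely many complex curves (4.1) have a torsion point, for the base point $\infty$, that is not a branch point.*

*Proof.* Use 4.3 for $n\ge n_0(s)$, and 5.3 for each of the remaining values of $n$. ∎

**Remark 5.5.** The curve $y^3=x^4+ax^2+b$ is a double cover of the elliptic curve $y^3=X^2+aX+b$, ramified at $\infty$ and at $P=(0,b^{1/3})$. As $a$ and $b$ vary, the image of $P$ runs through points of arbitrarily large finite order. The divisor $2(P-\infty)$ is the pull-back of the corresponding divisor on the elliptic curve. So the conclusion of Theorem 5.3 is false for $(n,s)=(3,4)$.
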